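\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ZMG}{\widetilde{\mathbb Z}^{3}}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\B}{\mathsf B}
\newcommand{\Capa}{\operatorname{cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}

\title{On the scaling limit of loop-soup clusters in three dimensions}
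\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, at every sufficiently small intensity $\alpha$, the clusters of the
random walk loop soup on $\Z^3$ and of the metric-graph loop soup on $\ZMG$ converge,
at a polynomial rate, to the clusters of the Brownian loop soup on $\R^3$. No small
loops are removed. Cai and Ding have shown that this convergence fails on $\ZMG$ at
intensity $\frac12$.

In the same range, we show that the one-arm probability on $\Z^3$ is asymptotic to a
constant times $r^{-\xi(\alpha)}$, where $\xi(\alpha)$ is the Brownian one-arm
exponent, and that the multi-point connection probabilities have M\"obius covariant
scaling limits. Nearest-neighbor loop percolation on $\Z^3$ thus has uncountably many
conformally invariant scaling limits, with pairwise distinct exponents.

The main ingredient is that two disjoint chains of loops cross an annulus with an
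exponent larger than three. The sharp asymptotics follow by coupling two conditioned
clusters at a scale where both have long stopped growing.
\end{abstract}

\tableofcontents

\section{Introduction}

Loop soups are Poisson ensembles of Markovian loops. The Brownian version is due to
Lawler and Werner~\cite{LW04}, the random walk version to Lawler and Trujillo
Ferreras~\cite{LTF07}, and the metric-graph version to Lupu~\cite{Lup16}. In the plane,
up to the critical intensity, the outermost cluster boundaries of the two lattice models
converge to those of the Brownian model~\cite{BCL16,Lup19}, which form a conformal
loop ensemble~\cite{SW12}.

In this paper, we consider the corresponding question in dimension three. Brownian
loop-soup clusters in $\R^3$ are conformally invariant random fractals, whose phase
transition and dimension were studied by Jego and Lupu~\cite{JL26} and by
Gao~\cite{Gao26}. Large lattice loops are known to converge to Brownian
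loops~\cite{SS18,Qia26}. This does not settle the convergence of clusters, because a
box of side $N$ also contains order $N^3$ microscopic loops, which may join large loops
that are not connected in the limit. Werner~\cite{Wer21} conjectured that they do not
do so at the critical intensity $\frac12$ of the metric graph. Cai and
Ding~\cite{CD25a,CD26} proved that they do: the critical clusters have a scaling limit,
but its dimension is strictly larger than that of the Brownian clusters. As far as we
know, neither lattice model was known to converge to the Brownian clusters at any
subcritical intensity.

We prove this convergence for all sufficiently small intensities
(Theorem~\ref{thm:limit}). We then use it to obtain exact power laws on $\Z^3$
(Theorem~\ref{thm:one-arm}) and the conformal covariance of the limiting connection
probabilities (Theorem~\ref{thm:k-point}).

\subsection{Convergence of clusters}

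For $\mathbb X\in\{\R^3,\Z^3,\ZMG\}$, let $\LL_{\mathbb X}^\alpha$ be the loop soup of
intensity $\alpha$ on $\mathbb X$, normalized as in~\cite{Gao26}; see
Section~\ref{sec:pre}. A \emph{chain} is a finite sequence of loops in which
consecutive loops intersect. We identify a chain with the union of the ranges of its
loops. Two loops are equivalent if they belong to a common chain, and a \emph{cluster}
is the closure of the union of an equivalence class. We write $A\lr A'$ if the sets $A$
and $A'$ intersect or some chain meets both. Let $B(x,r)$ be the open Euclidean ball,
and put $B_r:=B(0,r)$.

\begin{theorem}[Scaling limit]\label{thm:limit}
There exist $\alpha_0,b>0$ such that the following holds for $0<\alpha\le\alpha_0$,
$\mathbb X\in\{\Z^3,\ZMG\}$ and all large $N$. One can couple
$N^{-1}\LL^\alpha_{\mathbb X}$ with $\LL^\alpha_{\R^3}$ so that, with probability at
least $1-N^{-b}$, there is a one-to-one partial matching between their clusters with
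these properties:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item every cluster of either soup that meets $B_{N^b}$ and has diameter at least
$N^{-b}$ is matched;
\item matched clusters are within Hausdorff distance $N^{-2b}$ of each other.
\end{enumerate}
\end{theorem}

The limit is M\"obius invariant by~\cite{JL26}. Let $\xi=\xi(\alpha)$ be the one-arm
exponent of $\LL^\alpha_{\R^3}$. For $\alpha\le\frac12$, it is
known~\cite{CD25a,JL26,Gao26} that $\frac12<\xi<1$ and
\begin{equation}\label{eq:xi}
 \Pp(B_\eps\lr B_1^c\text{ in }\LL^\alpha_{\R^3})\asymp\alpha\,\eps^{\xi},
 \qquad 0<\eps\le\tfrac12 .
\end{equation}
By~\cite[Theorems~1.1 and~1.4]{Gao26}, the limiting clusters have Hausdorff dimension
$3-\xi(\alpha)$, and $\xi$ is strictly decreasing. Different intensities therefore give
different scaling limits.

\subsection{One-arm asymptotics}

Let $p_r^{\Z^3,\alpha}$ be the probability that $0\lr\Z^3\setminus(-r,r)^3$ in
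$\LL^\alpha_{\Z^3}$. Chang and Sapozhnikov~\cite{CS16} bounded it between two
different powers of $r$. For small $\alpha$, their bounds were improved
in~\cite[Theorem~1.11]{Gao26} to
\[
 c\alpha r^{-1+c\alpha}\le p_r^{\Z^3,\alpha}\le C\alpha r^{-1+C\alpha},
\]
and the existence of a power law was left open there. The next theorem identifies the
exponent and shows that there is no subpolynomial correction.

\begin{theorem}[One-arm asymptotics]\label{thm:one-arm}
For every $0<\alpha\le\alpha_0$, there is $c(\alpha)\in(0,\infty)$ such that
\[
 p_r^{\Z^3,\alpha}=c(\alpha)\,r^{-\xi(\alpha)}\bigl(1+O(1/\log r)\bigr)
 \qquad\text{as }r\to\infty .
\]
The same holds, with another constant, for Euclidean balls in place of cubes.
\end{theorem}

\subsection{Connection probabilities and conformal covariance}

Let $k\ge2$, and let $\PP$ be a partition of $\{1,\dots,k\}$ without singletons. Given
sets $S_1,\dots,S_k$, draw an edge between $i$ and $j$ whenever $S_i\lr S_j$. Let
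$\mathcal E_\PP(S_1,\dots,S_k)$ be the event that each block of $\PP$ lies in one
component of this graph. When the $S_i$ are single vertices, this says that the
vertices of each block lie in a common cluster.

\begin{theorem}[Conformal covariance]\label{thm:k-point}
For every $0<\alpha\le\alpha_0$, there is $c_*=c_*(\alpha)\in(0,\infty)$ with the
following property. For all $k,\PP$ as above and all distinct $x_1,\dots,x_k\in\R^3$,
the limit
\[
 \Gamma_\PP(x_1,\dots,x_k):=\lim_{\eps_1,\dots,\eps_k\downarrow0}
 \frac{\Pp\bigl(\mathcal E_\PP(B(x_1,\eps_1),\dots,B(x_k,\eps_k))
 \text{ in }\LL^\alpha_{\R^3}\bigr)}{(\eps_1\cdots\eps_k)^{\xi}}
\]
exists in $(0,\infty)$. If $x_i^N\in\Z^3$ and $x_i^N/N\to x_i$, then
\[
 \lim_{N\to\infty}N^{k\xi}\,
 \Pp\bigl(\mathcal E_\PP(\{x_1^N\},\dots,\{x_k^N\})\text{ in }\LL^\alpha_{\Z^3}\bigr)
 =c_*^k\,\Gamma_\PP(x_1,\dots,x_k).
\]
Moreover, if $f$ is a M\"obius transformation that is finite at every $x_i$, and $|f'|$
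is its local dilation factor, then
\begin{equation}\label{eq:cov}
 \Gamma_\PP(f(x_1),\dots,f(x_k))
 =\Gamma_\PP(x_1,\dots,x_k)\prod_{i=1}^k|f'(x_i)|^{-\xi}.
\end{equation}
\end{theorem}

In particular, $\Pp(0\lr x)\sim C(\alpha)|x|^{-2\xi}$ on $\Z^3$, and the limiting
three-point function is a multiple of $(|x_1-x_2||x_2-x_3||x_3-x_1|)^{-\xi}$. If the
clusters and the unvisited vertices are given independent fair signs, then
inclusion--exclusion shows that the correlation functions of the resulting spin model
have limits satisfying~\eqref{eq:cov}. Results of this type were proved by
Camia~\cite{Cam24} for critical percolation on the triangular lattice, and by Cai and
Ding~\cite{CD26} for the critical metric-graph loop soup. On $\ZMG$, the latter model
has the exponent $\frac12$ of the Gaussian free field. In our setting there is no
isomorphism with the free field, and no formula for $\xi(\alpha)$ is known.

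\subsection{A two-arm estimate}

Let $\mathsf D(x;r,R)$ be the event that there are two disjoint chains, each meeting
both $B(x,r)$ and $B(x,R)^c$. The two chains may belong to the same cluster.

\begin{theorem}[Two-arm estimate]\label{thm:two-arm}
There exist $\gamma\in(0,1]$ and $C<\infty$ such that, for $0<\alpha\le\alpha_0$ and
each of the three loop soups,
\[
 \Pp(\mathsf D(x;r,R))\le C(r/R)^{3+\gamma},\qquad x\in\R^3,\ 1\le r\le R .
\]
\end{theorem}

On the critical metric graph, two distinct clusters already cross with exponent
$\frac52$, and microscopic pivotal loops are abundant~\cite{CD25b}. The two regimes
thus lie on opposite sides of the value $3$.

\begin{remark}[Range of intensities]
Our constant $\alpha_0$ is not explicit, and we do not prove these results in the whole
subcritical phase. The proof of Theorem~\ref{thm:limit} needs $\alpha$ to be small only
through Theorem~\ref{thm:two-arm}; its other inputs are known for all $\alpha<\frac12$.
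By~\cite{CD26}, its conclusion is false on $\ZMG$ at $\alpha=\frac12$.
\end{remark}

\subsection{Proof strategy}

At small intensity, a chain usually crosses a given scale with a single loop. A loop
crosses an annulus of ratio $M$ at cost $M^{-1}$, and it must cross twice. Two disjoint
loops therefore cost $M^{-2-\xi_3(2,2)}$, where $\xi_3$ denotes the Brownian
intersection exponent, and $\xi_3(2,2)>\xi_3(2,1)=1$. To multiply this bound over
scales, we reveal the soup from the inside out and weight each configuration
exponentially in the number of unfinished excursions. This gives
Theorem~\ref{thm:two-arm}.

Now take a shortest chain between two large loops. Deleting an intermediate loop leaves
two disjoint large chains. By Theorem~\ref{thm:two-arm} and a union bound, such chains
stay far apart, so the deleted loop cannot be small. Hence the connections between
large loops are made by loops that the coupling of~\cite{SS18} approximates, which
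gives Theorem~\ref{thm:limit}.

Theorems~\ref{thm:one-arm} and~\ref{thm:k-point} concern rare events, so we need to
replace a vertex by a mesoscopic ball. We grow the cluster of a source scale by scale.
If it stops growing for many scales, then the next loop to hit it sees only its
capacity. Conditioned on an arm, a pause of $g$ scales costs only $e^{-O(\alpha g)}$.
Two independent clusters thus soon make a long pause together, and their sources are
forgotten. The resulting error is summable over dyadic scales.

Forgetting the source of an arm is a classical step in planar
percolation~\cite{Kes86,GPS13,Cam24}. Exact power laws have also been obtained by
comparing consecutive scales for three-dimensional loop-erased random
walk~\cite{Koz07,LS19}. The capacity recursions in Section~\ref{sec:rec} are versions
of those in~\cite{Gao26}.

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:pre} collects the inputs. Section~\ref{sec:two-arm} proves
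Theorem~\ref{thm:two-arm} for the lattice models. Section~\ref{sec:limit} transfers it
to $\R^3$ and proves Theorem~\ref{thm:limit}. Section~\ref{sec:forget} shows that an
arm forgets its source, and Section~\ref{sec:asymp} deduces
Theorems~\ref{thm:one-arm} and~\ref{thm:k-point}.

\section{Preliminaries}\label{sec:pre}

Give a nearest-neighbor path of length $n\ge0$ in $\Z^3$ the weight $6^{-n}$. The
random walk loop measure $\mu$ gives a rooted loop of length $n\ge2$ the mass
$n^{-1}6^{-n}$. On $\R^3$ and $\ZMG$, the loop measure is
$\iint t^{-1}p_t(x,x)\Pp_t^{x,x}\,dx\,dt$, where $p_t$ and $\Pp_t^{x,x}$ are the heat
kernel and the bridge law of Brownian motion. In each case we forget the root, and
$\LL^\alpha_{\mathbb X}$ is the Poisson process with $\alpha$ times this intensity.
Recording the successive vertices visited by the loops of $\LL^\alpha_{\ZMG}$, and
discarding trivial sequences, gives $\LL^\alpha_{\Z^3}$~\cite{Lup16}.

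Throughout, $\alpha\le\alpha_0\le\frac14$, and $\alpha_0$ will be decreased finitely
many times. Until Section~\ref{sec:asymp}, the constants $c,C$ are absolute, while
$C_\alpha$ may depend on $\alpha$.

\subsection{Known properties of the loop soups}

\begin{lemma}\label{lem:known}
In each of the three models, for $1\le r\le R$,
\begin{align}
 \Pp(B_r\lr B_R^c)&\le C(r/R)^{1/2},\label{eq:cross}\\
 \Pp(B_r\lr B_R^c\text{ by loops of diameter at most }r)&\le Ce^{-cR/r}.\label{eq:trunc}
\end{align}
\end{lemma}

On $\ZMG$, these follow from \cite[Theorem~1.2]{CD24} and \cite[Lemma~7.1]{Gao26}, and
on $\Z^3$ they follow by projection. On $\R^3$, they follow from~\eqref{eq:xi} and
\cite[Theorem~1.8]{Gao26}.

\begin{lemma}[\cite{SS18}]\label{lem:SS}
For $\mathbb X\in\{\Z^3,\ZMG\}$ and large $L$, one can couple $\LL^\alpha_{\mathbb X}$
and $\LL^\alpha_{\R^3}$ so that the following holds with probability at least
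$1-L^{-c}$. There is a one-to-one partial matching of their loops in which every loop
contained in $B_L$ with diameter at least $L^{9/10}$ is matched, and matched loops are
within Hausdorff distance $L^{4/5}$.
\end{lemma}

The coupling in \cite[Theorem~2.2]{SS18} matches the loops rooted in a box of side of
order $L$ whose duration is at least of order $L^{3/2}$, with error $O(L^{3/4}\log L)$.
It gives the statement above because the expected number of shorter loops in that box
with diameter at least $L^{9/10}$ is at most $Ce^{-L^c}$.

\subsection{Random walk estimates}

Put $\B_r:=B_r\cap\Z^3$, and let $\partial\B_r$ be its outer vertex boundary. Note that
$\B_1=\{0\}$. Let $\nu_{u,v}$ be the weight measure on paths from $u$ to $v$. Its mass
is the Green function $G(u,v)\asymp(1+|u-v|)^{-1}$. For finite $K$ and $v\in K$, let
$e_K(v)$ be the probability that a walk from $v$ never returns to $K$, and put
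$\Capa(K):=\sum_ve_K(v)$. Then $\Capa(\B_r)\asymp r$ for $r\ge1$. Let $H_s(x,\cdot)$ be
the exit distribution from $\B_s$. By \cite[Chapter~6]{LL10}, if $r\ge1$,
$K\subset\B_r$, $x\in\B_r$ and $|y|,s\ge4r$, then
\begin{align}
 \Pp_y(\text{the walk first enters $K$ at }v)&=G(y,0)\,e_K(v)\,(1+O(r/|y|)),\label{eq:hit}\\
 H_s(x,u)&=H_s(0,u)\,(1+O(r/s)).\label{eq:harnack}
\end{align}

We use two facts on intersections.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Start $k+l$ independent Brownian motions uniformly on $\partial B_1$ and
stop them on $\partial B_M$. The first $k$ avoid the last $l$ with probability
$M^{-\xi_3(k,l)+o(1)}$. One has $\xi_3(2,2)>\xi_3(2,1)=1$; see \cite{Law91,Law98}.
\item\label{F2} There is $\eta>0$ such that the following holds for $1\le s\le t$. Start
a walk in $\B_s$ and stop it on leaving $\B_t$. With probability at least $1-C(s/t)^4$,
its range is such that an independent walk from any point of $\B_s$ avoids it until
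leaving $\B_t$ with probability at most $(s/t)^\eta$; see \cite{Law96} and
\cite[Section~3]{SS18}.
\end{enumerate}

\begin{lemma}\label{lem:four}
There is $\zeta\in(1,2)$ such that, for $1\le r\le R$, any four independent walks
started in $\B_r$ and stopped on leaving $\B_R$ satisfy
\[
 \Pp\bigl((X^1\cup X^2)\cap(X^3\cup X^4)=\varnothing\bigr)\le C(r/R)^\zeta .
\]
\end{lemma}

\begin{proof}
Fix $1<\zeta<\xi_3(2,2)\wedge2$. By \ref{F1} and the Harnack inequality, we can fix
$M\ge10$ such that the corresponding probability for Brownian motions started anywhere
in $B_2$ and stopped on $\partial B_{M/2}$ is at most $\frac12M^{-\zeta}$.

Consider walks started in $\B_{r+1}$, and fix $\eps>0$. By the invariance principle,
with probability at least $1-\frac12M^{-\zeta}-o(1)$ as $r\to\infty$, one of $X^1,X^2$
and one of $X^3,X^4$ come within distance $\eps r$ of each other before leaving
$\B_{2Mr/3}$. Cover this ball by $C(M/\eps)^3$ balls of radius $2\eps r$, so that any two
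of its points at distance at most $\eps r$ lie in a common one. Apply \ref{F2}, with
radii $2\eps r$ and $r$, at the first visit of the first walk to each small ball. Then
apply the Markov property when the second walk first enters a small ball that the first
visited before leaving $\B_{2Mr/3}$. This shows that the two walks come that close and
yet do not intersect before leaving $\B_{Mr}$ with probability at most
$CM^3\eps+(2\eps)^\eta$.

Taking $\eps$ small, we see that for all large $r$, the non-intersection probability
from $\B_{r+1}$ to $\partial\B_{Mr}$ is at most $M^{-\zeta}$. The lemma follows from the
Markov property at the radii $M^jr$.
\end{proof}

\subsection{Cutting a loop at a visit}

The next lemma is a lattice version, with a sharp constant, of the splitting estimates
in \cite[Section~3]{Gao26}. Let $r\ge1$, $K\subset\B_r$ and $s\ge4r$. A \emph{visit} of
a loop to $K$ is a subpath that meets $K$, has both endpoints in $\partial\B_s$, and is
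otherwise contained in $\B_s$. Removing a visit from the loop leaves a path $\omega$,
which we call its \emph{complement}. Set
\[
 \bar\nu_s:=\sum_{u,v\in\partial\B_s}H_s(0,u)H_s(0,v)\,\nu_{u,v},
 \qquad Q(A):=\nu_{0,0}(\omega\text{ meets }A).
\]
The function $Q$ is increasing, and $Q(\B_s^c)\asymp1/s$.

\begin{lemma}\label{lem:cut}
For every nonnegative function $f$ of a path,
\begin{equation}\label{eq:cut}
 \int\sum_{\text{visits of }\ell}f(\text{complement})\,\mu(d\ell)
 =\Capa(K)\,\bar\nu_s(f)\,(1+O(r/s)).
\end{equation}
Moreover, for every $A\subset\B_s^c$,
\begin{equation}\label{eq:nuQ}
 \bar\nu_s(\omega\text{ meets }A)=Q(A),\qquad
 \bar\nu_s(\omega\text{ meets $A$ and }K)\le C(r/s)\,Q(A).
\end{equation}
\end{lemma}

\begin{proof}
Rooting the loop at the beginning of the visit cancels the factor $n^{-1}$. The left
side of~\eqref{eq:cut} is thus $\sum_{u,v}Z(v,u)\nu_{u,v}(f)$, where $Z(v,u)$ is the
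weight of all visits from $v$ to $u$. For $y\in K$, let $h(y,v)$ be the probability that
a walk from $y$ leaves $\B_s$ at $v$ before returning to $K$, and put
$e(y):=\sum_vh(y,v)=e_K(y)(1+O(r/s))$. Decomposing at the first point in $K$ gives
\[
 Z(v,u)=\sum_{y\in K}h(y,v)H_s(y,u).
\]
Let $G_s$ be the Green function in $\B_s$. For $x,y\in K$, last-exit decompositions give
$H_s(x,v)=\sum_{z\in K}G_s(x,z)h(z,v)$ and $\sum_{z\in K}G_s(y,z)e(z)=1$. Hence
$\sum_yh(y,v)=\sum_xe(x)H_s(x,v)$, and~\eqref{eq:cut} follows from~\eqref{eq:harnack}.

For $y\notin\B_s$, harmonicity gives $\sum_vH_s(0,v)G(y,v)=G(y,0)$. Stopping at the
first point in $A$ then gives the identity in~\eqref{eq:nuQ}. For the inequality, by
time reversal it suffices to count paths that visit $K$ and later $A$. Reaching $K$
costs $Cr/s$, and the rest has weight at most $CQ(A)$ by~\eqref{eq:harnack}.
\end{proof}

We now fix a large absolute integer $\Lambda$. We require that all the errors $O(r/s)$,
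$O(r/|y|)$ and $Cr/s$ above are at most $\frac12$ when $s,|y|\ge\Lambda r$, that a walk
from outside $\B_{\Lambda r}$ hits $\B_r$ with probability at most $\frac18$, and that
the right side of~\eqref{eq:cross} is at most $\frac12$ when $R\ge\Lambda r/2$. A loop
has only one visit if the complement of a visit avoids $K$. Lemma~\ref{lem:cut}
therefore gives
\begin{equation}\label{eq:mass}
 \mu(\ell\text{ meets $K$ and }A)\asymp\Capa(K)\,Q(A)\le C,
 \qquad K\subset\B_r,\ A\subset\B_{\Lambda r}^c .
\end{equation}
Superposing $\lfloor1/(4\alpha)\rfloor$ independent soups, as
in~\cite[Lemma~4.4]{Gao26}, we also obtain
\begin{equation}\label{eq:thin}
 \Pp(B_r\lr B_{\Lambda r/2}^c)\le C\alpha,\qquad r\ge1 .
\end{equation}

\section{The two-arm estimate}\label{sec:two-arm}

This section proves Theorem~\ref{thm:two-arm} for $\mathbb X\in\{\Z^3,\ZMG\}$. On
$\ZMG$, we include in $\B_r$ the edges between its vertices, we say that a path leaves
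$\B_r$ when it visits $\partial\B_r$, and we compute with the sequence of vertices that
a path visits.

\subsection{Excursions}

Let $r\ge1$, and consider a loop that meets $\B_r$ and leaves $\B_{\Lambda r}$. An
\emph{$r$-excursion} of this loop starts at the first exit from $\B_{\Lambda r}$ after
a time spent in $\B_r$, and ends at the next return to $\B_r$. Let $n(r)$ be the total
number of $r$-excursions in the soup. Let $\mathcal F_r$ be generated by the loops that
meet $\B_r$, with their $r$-excursions erased except for the endpoints.

The product form of the loop measure gives the following Markov property; see also
\cite{Wer16,AS19}. Given $\mathcal F_r$, the $r$-excursions are independent, and an
excursion with endpoints $u,v$ is a walk from $u$ conditioned to first enter $\B_r$ at
$v$. The loops that avoid $\B_r$ form an independent soup.

Write $e=e_{\B_r}$. By~\eqref{eq:hit}, the loops with exactly $m\ge1$ excursions have
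mass at most $\sum_v8^{-(m-1)}Ce(v)/r\le C8^{-m}$. Consequently,
\begin{equation}\label{eq:moment}
 \Ee\,4^{n(r)}\le C .
\end{equation}

Let $M\ge100\Lambda^2$ and $R=Mr$; no constant below depends on $M$. Note that
$\mathcal F_r\subset\mathcal F_R$. Call an $r$-excursion \emph{long} if it leaves
$\B_{R/\Lambda}$. A long excursion has two \emph{legs}. The first is its initial part,
up to the first exit from $\B_{R/2\Lambda}$. The second is the part of its time reversal
between the first exit from $\B_{\Lambda r}$ and the first exit from $\B_{R/2\Lambda}$.

\begin{lemma}\label{lem:legs}
Let $\omega$ be a walk from $u\in\partial\B_{\Lambda r}$ conditioned to first enter
$\B_r$ at $v$, and let $m$ be the number of $R$-excursions in $\omega$. For every
$f\ge0$,
\[
 \Ee\bigl[2^mf(\text{legs of }\omega);\ \omega\text{ is long}\bigr]
 \le\frac CM\max_{u'\in\partial\B_{\Lambda r}}\Ee f(X^u,X^{u'}),
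\]
where $X^u,X^{u'}$ are independent walks from $u,u'$ stopped on leaving
$\B_{R/2\Lambda}$. In particular, $\Ee\,2^m\le1+C/M$.
\end{lemma}

\begin{proof}
The law of $\omega$ is the path weight divided by a constant that is at least $ce(v)/r$,
by~\eqref{eq:hit}. Cut a long path into its first leg, a middle part, its second leg,
and a final part. The reversed final part goes from $v$ to $\partial\B_{\Lambda r}$
without returning to $\B_r$, so these parts have total weight at most $2e(v)$. The
middle part joins two given points of $\partial\B_{R/2\Lambda}$, leaves
$\B_{R/\Lambda}$, and contains all the $R$-excursions. The middle parts with $m$ such
excursions have weight at most $C8^{-m}/R$, since each return to $\B_R$ costs $\frac18$
and the last stretch costs a Green function of order $1/R$. We sum over $m$ and drop
the condition that the legs avoid $\B_r$. The total factor is $Cr/R$.
\end{proof}

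\subsection{The recursion}

Let $\mathsf A_r$ be the event that there are two long $r$-excursions such that the
legs of one are disjoint from the legs of the other. Let $\mathsf F_r$ be the event that
the loops avoiding $\B_r$ connect $B_{R/\Lambda+1}$ to $B_{R-1}^c$. Both events are
determined by the parts of the loops inside $\B_R$, so they belong to $\mathcal F_R$.

\begin{proposition}[Recursion]\label{prop:rec}
If $M$ is large enough, then for all $r\ge1$,
\[
 \Ee\bigl[2^{n(R)}\mathbf 1_{\mathsf A_r\cup\mathsf F_r}\bigm|\mathcal F_r\bigr]
 \le C\bigl(M^{-2-\zeta}+\sqrt\alpha\bigr)\,2^{n(r)} .
\]
\end{proposition}

\begin{proof}
Condition on $\mathcal F_r$ and put $n=n(r)$. Write $n(R)=m_0+m_1+\dots+m_n$, where
$m_0$ counts the $R$-excursions of the loops avoiding $\B_r$, and $m_i$ counts those in
the $i$th $r$-excursion. These variables are independent. We have $\Ee4^{m_0}\le C$
by~\eqref{eq:moment}, and $\Ee2^{m_i}\le\frac32$ by Lemma~\ref{lem:legs}.

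For $\mathsf A_r$, sum over the pair of excursions, apply Lemma~\ref{lem:legs} to each,
and apply Lemma~\ref{lem:four} to the four legs. The contribution is at most
\[
 n^2\,(C/M)^2\,CM^{-\zeta}\,(3/2)^n\le CM^{-2-\zeta}\,2^n .
\]
The event $\mathsf F_r$ is independent of $m_1,\dots,m_n$ and has probability at most
$C\alpha$ by~\eqref{eq:thin}. By the Cauchy--Schwarz inequality, it contributes at most
$C\sqrt\alpha\,(3/2)^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two-arm} on $\Z^3$ and $\ZMG$]
Put $\gamma=(\zeta-1)/2$. Choose first $M$ and then $\alpha_0$ so that the factor in
Proposition~\ref{prop:rec} is at most $M^{-3-\gamma}$.

Suppose that a chain $\ell_1,\dots,\ell_q$ is such that $\ell_1$ meets $\B_r$ and
$\ell_q$ meets $B_{Mr}^c$. Let $\ell_i$ be its last loop that meets $\B_r$. Either
$\ell_i$ contains a long $r$-excursion, or $\ell_{i+1},\dots,\ell_q$ realize
$\mathsf F_r$. Two disjoint such chains therefore force $\mathsf A_r\cup\mathsf F_r$.

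It follows that two disjoint chains from $\B_r$ to $B_{M^kr}^c$ force
$\mathsf A_{M^jr}\cup\mathsf F_{M^jr}$ for every $0\le j<k$. By
Proposition~\ref{prop:rec} and~\eqref{eq:moment}, this has probability at most
$M^{-(3+\gamma)k}\,\Ee2^{n(r)}\le CM^{-(3+\gamma)k}$. General radii follow by
monotonicity, and general centers by moving to a nearest vertex.
\end{proof}

\section{Convergence of clusters}\label{sec:limit}

We work with the coupling of Lemma~\ref{lem:SS}. Put $\theta=\gamma^2/2000$ and
\[
 h=L^{4/5},\qquad \rho=L^{1-\gamma/50},\qquad s=L^{1-4\theta},\qquad
 d=L^{1-3\theta},\qquad N=L^{1-2\theta},\qquad R=L^{1-\theta}.
\]
These scales are listed in increasing order.

Suppose that Theorem~\ref{thm:two-arm} holds for a given soup, and let
$1\le t\le t'\le L$. A union bound over a grid of mesh $t$ shows that two disjoint chains
in $B_L$, each of diameter at least $t'$, come within distance $2t$ with probability at
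most
\begin{equation}\label{eq:union}
 C(L/t)^3(t/t')^{3+\gamma}\le C(L/t')^4(t/L)^\gamma .
\end{equation}
Hence, except with probability $CL^{-c}$, this soup has the following two properties.
\begin{enumerate}[label=(\alph*)]
\item\label{Ga} Two loops in $B_L$ of diameter at least $\rho$ intersect if they are
within distance $2h$.
\item\label{Gb} Two chains in $B_L$ of diameter at least $s$ intersect if they are
within distance $2\rho$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:two-arm} on $\R^3$]
By translation and scale invariance, it suffices to bound the probability of
$\mathsf D(0;N,tN)$, which does not depend on $N$. Except with a probability that tends
to zero with $\eta$, this event is realized by two chains in $B_{N/\eta}$ whose mutual
distance and loop diameters are all at least $\eta N$. Fix $\eta$ and let $L\to\infty$.
With probability tending to one, these loops are matched and the lattice soup
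satisfies~\ref{Ga}. Their partners then form two disjoint lattice chains, which realize
$\mathsf D(0;2N,tN/2)$. The lattice estimate gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Except with probability $CL^{-c}$, the matching of Lemma~\ref{lem:SS} exists and both
soups satisfy \ref{Ga} and \ref{Gb}. By Lemma~\ref{lem:known}, we may also assume the
following for both soups.
\begin{enumerate}[label=(\alph*),start=3]
\item\label{Gc} Every cluster that meets $B_R$ is contained in $B_{L/2}$.
\item\label{Gd} Every chain in $B_L$ made of loops of diameter at most $2s$ has diameter
at most $d$.
\end{enumerate}

Let $\mathcal C$ be a cluster of either soup that meets $B_R$, and let $\ell,\ell'$ be
two of its loops with diameter at least $s$. Take a shortest chain
$\ell=\ell_0,\dots,\ell_q=\ell'$. For $0<i<q$, the chains $\ell_0,\dots,\ell_{i-1}$ and
$\ell_{i+1},\dots,\ell_q$ are disjoint, have diameter at least $s$, and are within
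distance $\diam(\ell_i)$. By \ref{Gb} and \ref{Gc}, $\diam(\ell_i)>2\rho$. Thus every
$\ell_i$ is matched. The partners lie in $B_L$ and have diameter at least $\rho$, and
consecutive partners are within distance $2h$. By \ref{Ga}, they form a chain. So the
partners of all the loops of $\mathcal C$ with diameter at least $s$ lie in one cluster.

Call two clusters meeting $B_R$, one from each soup, \emph{paired} if they contain
matched loops that both have diameter at least $s$. We have just shown that a cluster
is paired with at most one other.

Suppose that $\mathcal C$ meets $B_{R/2}$ and has diameter at least $10d$. By \ref{Gd},
each point of $\mathcal C$ is within distance $d$ of a loop of $\mathcal C$ with
diameter larger than $2s$. Hence $\mathcal C$ is paired with a cluster $\mathcal C'$,
and lies within distance $d+h\le2d$ of it. In particular, $\diam(\mathcal C')\ge6d$. The
same argument then shows that $\mathcal C'$ lies within distance $2d$ of $\mathcal C$.

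Keep these pairs and divide all lengths by $N$. The Brownian soup keeps its law, and
$R/N=N/d=L^\theta$. The theorem follows for any sufficiently small $b>0$.
\end{proof}

\section{Forgetting the source}\label{sec:forget}

In this section we work on $\Z^3$. Put $r_j=\Lambda^j$ and $\B^j=\B_{r_j}$. Fix $n$, and
let $T=\Z^3\setminus\B^n$. For a set $S$, let $\OO(S)$ be the partition of
$T\cup\{*\}$ into connected components, where we use only the loops that meet $\B^n$
and join every vertex of $S$ to the extra point $*$. The arm event $\{S\lr T\}$ says
that $*$ is not a singleton. The partition $\OO(S)$ is independent of the loops that
avoid $\B^n$.

\begin{proposition}\label{prop:forget}
Let $w\ge1$ and $1\le s,s'\le r_{n-w}$. The total variation distance between the law of
$\OO(\B_s)$ given $\B_s\lr T$ and the law of $\OO(\B_{s'})$ given $\B_{s'}\lr T$ is at
most $C_\alpha w^{-2}$.
\end{proposition}

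\subsection{Capacity recursions}\label{sec:rec}

Let $S=\B_s$. For $r_j\ge s$, let $\KK_j$ be the set of vertices connected to $S$ by the
loops contained in $\B^j$. For $0\le j\le n$, let $\TT_j$ be the set of vertices
connected to $T$ by the loops that avoid $\B^j$. Define
\[
 A_j:=\Ee\Capa(\KK_j),\qquad \sigma_j:=\Pp(S\lr(\B^j)^c),\qquad
 Q_j:=\Ee Q(\TT_j),\qquad \pi_j:=\Pp(\B^j\lr T).
\]
Then $A_j$ is nondecreasing and $Q_j$ is nonincreasing.

Given the sets $\KK_i$ for $i\le j$, the loops that leave $\B^j$ or avoid $\KK_j$ still
form a Poisson process with their original intensity. Together with $\KK_j$, they
determine the later sets $\KK_i$ and the partition $\OO(S)$. Thus $(\KK_j)$ is a Markov
chain. Put $F_j(K):=\Pp(S\lr T\mid\KK_j=K)$.

\begin{lemma}\label{lem:rec}
Whenever the quantities are defined,
\begin{gather}
 \pi_j\le Cr_jQ_j,\qquad Q_i\le C(1+C\alpha)^{j-i}Q_j\quad(i\le j),\label{eq:in}\\
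 \sigma_j\le CA_j/r_j,\qquad \sigma_{j+1}\ge c\alpha A_j/r_j,\qquad
 \sigma_n\ge c\alpha A_jQ_{j+1},\label{eq:out}\\
 F_j(K)\asymp\alpha\Capa(K)\,Q_j\qquad(K\subset\B^{j-1}).\label{eq:F}
\end{gather}
\end{lemma}

\begin{proof}
Suppose that a set $\omega$ is connected to $T$. Then either $\omega$ meets $\TT_j$, or
the connection uses a loop that meets $\B^j$. Hence, for deterministic $\omega$,
\begin{equation}\label{eq:dich}
 \Pp(\omega\lr T)\le\pi_j+\Pp(\omega\text{ meets }\TT_j).
\end{equation}
Let $K\subset\B^{j-1}$. By Palm's formula, \eqref{eq:dich} and~\eqref{eq:mass}, the
expected number of loops that meet $K$, leave $\B^j$, and are connected to $T$ by the
other loops is at most
\begin{equation}\label{eq:palm}
 C\alpha\Capa(K)\,(\pi_j/r_j+Q_j).
\end{equation}

Take a shortest chain from $\B^{j-2}$ to $T$, and consider its first loop that is not
contained in $\B^j$. If this loop meets $\B^{j-1}$, it is counted in~\eqref{eq:palm}
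with $K=\B^{j-1}$. Otherwise the loops contained in $\B^j$ connect $\B^{j-2}$ to
$(\B^{j-1})^c$. This has probability at most $C\alpha$ by~\eqref{eq:thin}, and is
independent of $\{\B^j\lr T\}$. Therefore
\[
 \pi_{j-2}\le C\alpha(\pi_j+r_jQ_j).
\]
The ratios $z_j=\pi_j/(r_jQ_j)$ thus satisfy $z_{j-2}\le C\alpha(z_j+1)$, and
$z_n,z_{n-1}\le C$ because $Q_n\asymp1/r_n$. For small $\alpha_0$, we get
$z_j\le C\alpha$ for all $j\le n-2$. Since $\TT_{j-1}=\TT_j$ unless $\B^j\lr T$, we have
$Q_{j-1}\le Q_j+C\pi_j/r_j=(1+Cz_j)Q_j$. This proves~\eqref{eq:in}.

In the other direction, take a shortest chain from $S$ to $(\B^{j+2})^c$, and let $\ell$
be its last loop that meets $\B^j$. If $\ell$ leaves $\B^{j+1}$, then either $\ell$ meets
$\KK_j$ or the other loops connect $S$ to $(\B^j)^c$. If it does not, then the loops
avoiding $\B^j$ connect $\B^{j+1}$ to $(\B^{j+2})^c$, an event independent of
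$\{S\lr(\B^j)^c\}$. As before,
\[
 \sigma_{j+2}\le C\alpha(\sigma_j+A_j/r_j).
\]
For the first two indices with $r_j\ge s$ we have $A_j\ge\Capa(\B_s)\ge cr_j$. Induction
gives $\sigma_j\le CA_j/r_j$.

Each lower bound in~\eqref{eq:out} and~\eqref{eq:F} comes from~\eqref{eq:mass}, by
asking for one loop that joins $\KK_j$ to $(\B^{j+1})^c$, $\KK_j$ to $\TT_{j+1}$, or $K$
to $\TT_j$. In each case, the two sets and the joining loop depend on disjoint classes
of loops. The upper bound in~\eqref{eq:F} follows from~\eqref{eq:palm}
and~\eqref{eq:in}.
\end{proof}

\subsection{Factorization after a pause}

\begin{lemma}\label{lem:factor}
Let $g$ be a large even integer and $g\le j\le n$. There is a probability measure,
depending only on $\alpha,g,j,n$, that is within total variation distance
$C\Lambda^{-g/4}$ of the law of $\OO(S)$ given $\KK_j=K$ and $S\lr T$, for every source
$S$ and every possible value $K\subset\B^{j-g}$.
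\end{lemma}

\begin{proof}
Put $m=j-g/2$, $\delta=\Lambda^{-g/4}$ and $\bar\nu=\bar\nu_{r_m}$. By~\eqref{eq:in},
for small $\alpha_0$,
\begin{equation}\label{eq:pim}
 \pi_m\le Cr_m(1+C\alpha)^{g/2}Q_j\le C\delta\,r_jQ_j .
\end{equation}
For a measurable set $E$ of partitions in which $*$ is not a singleton, define
\[
 \Psi(E):=\int_{\{\omega\not\subset\B^j\}}\Pp(\OO(\omega)\in E)\,\bar\nu(d\omega).
\]
This does not depend on $K$. By \eqref{eq:dich}, \eqref{eq:nuQ} and~\eqref{eq:in},
$\Psi(E)\le CQ_j$. We claim that
\begin{equation}\label{eq:factor}
 \Pp(\OO(S)\in E\mid\KK_j=K)=\alpha\Capa(K)\bigl(\Psi(E)+O(\delta Q_j)\bigr).
\end{equation}
In view of~\eqref{eq:F}, this proves the lemma, with $\Psi$ normalized to have mass one.

Let $\LL$ be an unconditioned soup. Let $\LL'$ be obtained by deleting its loops that
meet $K$ and are contained in $\B^j$. The left side of~\eqref{eq:factor} is the
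probability that $\OO(K)\in E$ in $\LL'$. Let $V$ be the total number of visits to $K$
by the loops of $\LL'$, in the sense of Lemma~\ref{lem:cut} with radius $r_m$. The arm
event implies $V\ge1$, so
\begin{equation}\label{eq:V}
 0\le\Ee[V;\OO(K)\in E]-\Pp(\OO(K)\in E)\le\Ee[V;V\ge2,\ K\lr T].
\end{equation}
We compute both expectations by Palm's formula and~\eqref{eq:cut}. This adds to $\LL'$ a
loop made of a visit and its complement $\omega\not\subset\B^j$. The measure on $\omega$
is $\alpha\Capa(K)(1+O(\delta))\bar\nu$.

We first discard the event that $\B^m\lr T$ in $\LL$. Since
$\bar\nu(\omega\not\subset\B^j)\le C/r_j$, this costs at most
$C\alpha\Capa(K)\,\delta Q_j$ by~\eqref{eq:pim}. Off this event, the clusters of $\LL$
that meet $T$ avoid $\B^m$. They are therefore clusters of $\LL'$, and they can meet the
union of $K$ and the added loop only along $\omega$. So the resulting partition is
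exactly $\OO(\omega)$, computed in $\LL$. This shows that $\Ee[V;\OO(K)\in E]$ equals the
right side of~\eqref{eq:factor}.

It remains to bound the last term in~\eqref{eq:V} off the discarded event. There,
$\omega$ is connected to $T$ by loops avoiding $\B^m$, and either $\omega$ meets $K$ or
$\LL'$ has a loop that meets $K$. In the first case, \eqref{eq:dich} and the second part
of~\eqref{eq:nuQ} bound the integral against $\bar\nu$ by
$C\delta(\pi_j/r_j+Q_j)\le C\delta Q_j$. In the second case, the extra loop is present
with probability at most $C\delta$ by~\eqref{eq:mass}, independently of the loops
avoiding $\B^m$. The integral is again at most $C\delta Q_j$. This
proves~\eqref{eq:factor}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:forget}}

We may assume that $w$ is large. Let $g$ be the least even integer with
$\Lambda^g\ge w^8$. Let $\widehat\Pp$ be the law given $S\lr T$. Under $\widehat\Pp$, the
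process $(\KK_j)_{j\le n}$ is the Doob transform of the original chain by $F$. Call the
scale $i$ \emph{free} if $\KK_i\subset\B^{i-1}$. Consider a block of scales
$(j,j+2g]\subset(n-w,n]$.

We first show that its first half is likely to contain a free scale. If
$r_{i-2}\ge s$ and $i$ is not free, then the loops contained in $\B^i$ but not in
$\B^{i-2}$ connect $\B^{i-2}$ to $(\B^{i-1})^c$. For $i=j+3,j+5,\dots,j+g-1$, these
events use disjoint classes of loops. They are also independent of the event that $j+1$
is not free, which has probability at most $\sigma_j$, and of $\{\B^{j+g}\lr T\}$. By
\eqref{eq:thin}, \eqref{eq:in} and~\eqref{eq:out}, for small $\alpha_0$,
\begin{equation}\label{eq:nofree}
\begin{aligned}
 \widehat\Pp(\text{no scale in }(j,j+g]\text{ is free})
 &\le\frac{\sigma_j\,(C\alpha)^{g/2-1}\,\pi_{j+g}}{\sigma_n}\\
 &\le C\alpha^{-1}\Lambda^g(C\alpha)^{g/2-1}\le C_\alpha\Lambda^{-g}.
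\end{aligned}
\end{equation}

Next, suppose that $i\in(j,j+g]$ is free and $\KK_i=K$. By~\eqref{eq:mass}, the original
chain stays at $K$ until scale $j+2g$ with probability at least $c$. By~\eqref{eq:F}
and~\eqref{eq:in}, the transformed chain does so with probability at least
\[
 c\,\frac{F_{j+2g}(K)}{F_i(K)}\ge c\,(1+C\alpha)^{-2g}=:q .
\]
In that case $\KK_{j+2g}\subset\B^{j+g}$. For small $\alpha_0$, we have
$q^2\ge cw^{-1/2}$.

Now run the transformed chains of the two sources independently through
$\lfloor w/2g\rfloor$ consecutive blocks. Call a block \emph{successful} if both chains
satisfy $\KK_{j+2g}\subset\B^{j+g}$. Condition on the past at the start of a block, and
stop each chain at its first free scale in the block. We see that the probability that
both have a free scale in the first half, and yet the block is not successful, is at
most $1-q^2$. With~\eqref{eq:nofree}, the probability that no block is successful is at
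most
\[
 C_\alpha w\Lambda^{-g}+(1-cw^{-1/2})^{\lfloor w/2g\rfloor}\le C_\alpha w^{-2}.
\]
The end of the first successful block is a stopping time for the pair of chains. By
Lemma~\ref{lem:factor}, the conditional laws of the two partitions at that time are
within distance $C\Lambda^{-g/4}\le Cw^{-2}$. This completes the proof. \qed

\section{One-arm asymptotics and connection probabilities}\label{sec:asymp}

From now on, all constants may depend on $\alpha$.

\subsection{Proof of Theorem~\ref{thm:one-arm}}

Let $U$ be either $(-1,1)^3$ or $B_1$, and set
\[
 u(s,N):=\Pp\bigl(\B_s\lr(NU)^c\text{ in }\LL^\alpha_{\Z^3}\bigr),\qquad
 v(\eps):=\Pp\bigl(B_\eps\lr U^c\text{ in }\LL^\alpha_{\R^3}\bigr).
\]
The function $v$ is nondecreasing and left-continuous, and $v(\eps)\asymp\eps^\xi$
by~\eqref{eq:xi}. Theorem~\ref{thm:limit} and scale invariance give, for large $N$ and
$N^{-b/2}\le\eps\le\frac12$,
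\begin{equation}\label{eq:sandwich}
 v\bigl((1-N^{-b})\eps\bigr)-N^{-b}\le u(\eps N,N)
 \le v\bigl((1+N^{-b})\eps\bigr)+N^{-b}.
\end{equation}

Choose $n$ with $r_n\le N<r_{n+1}$, and let $1\le t\le2$. The event $\B_s\lr(tNU)^c$ is
determined by $\OO(\B_s)$ and the loops that avoid $\B^n$. By~\eqref{eq:out}, its
probability is at least $\sigma_{n+2}\ge c\sigma_n$. Proposition~\ref{prop:forget}
therefore gives, for small $\eps$,
\begin{equation}\label{eq:ratio}
 \left|\frac{u(s,tN)}{u(s,N)}-\frac{u(s',tN)}{u(s',N)}\right|
 \le\frac C{\log^2(1/\eps)},\qquad 1\le s,s'\le\eps N .
\end{equation}

First take $s=\eps N$ and $s'=\eps'N$ with $\eps'<\eps$ fixed, and let $N\to\infty$.
By~\eqref{eq:sandwich}, the ratios $v(\eps/t)/v(\eps)$ and $v(\eps'/t)/v(\eps')$ differ
by at most $C/\log^2(1/\eps)$. This holds at first when all four arguments are
continuity points of $v$, and then always by left continuity. Hence the ratio has a
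limit as $\eps\downarrow0$. Since $v(\eps)\asymp\eps^\xi$, the limit is $t^{-\xi}$. Thus,
uniformly in $1\le t\le2$,
\begin{equation}\label{eq:vratio}
 v(\eps/t)/v(\eps)=t^{-\xi}+O\bigl(\log^{-2}(1/\eps)\bigr).
\end{equation}

Next take $\eps=N^{-b/4}$. By~\eqref{eq:sandwich} and~\eqref{eq:vratio},
$u(\eps N,tN)=v(\eps/t)(1+O(\log^{-2}N))$. Applying~\eqref{eq:ratio} with $s=1$ and
$s'=\eps N$, we obtain, uniformly in $1\le t\le2$,
\[
 u(1,tN)/u(1,N)=t^{-\xi}+O(\log^{-2}N).
\]
So $\log(N^\xi u(1,N))$ oscillates by $O(i^{-2})$ on $[2^i,2^{i+1}]$. It therefore
converges to a finite limit, with error $O(1/\log N)$. This proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:k-point}}

Take $U=B_1$. By Theorem~\ref{thm:one-arm}, and by summing~\eqref{eq:vratio} in the same
way, there are $c_1,c_2\in(0,\infty)$ such that
\begin{equation}\label{eq:const}
 u(1,N)\sim c_1N^{-\xi},\qquad v(\eps)\sim c_2\eps^\xi .
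\end{equation}
Set $c_*=c_1/c_2$. Constants may now depend on $x_1,\dots,x_k$. Fix $\rho>0$ such that
the balls $B(x_i,4\rho)$ are disjoint, and choose $n$ so that
$R:=r_n\in(\rho N/\Lambda,\rho N]$. For $\mathbf s=(s_1,\dots,s_k)$ with
$1\le s_i\le r_{n-1}$, put
\[
 E(\mathbf s):=\mathcal E_\PP(x_1^N+\B_{s_1},\dots,x_k^N+\B_{s_k}),\qquad
 W(\mathbf s):=\frac{\Pp(E(\mathbf s))}{\prod_iu(s_i,R)} .
\]
We write $\KK^i_j$, $A^i_j$ and $\sigma^i_j$ for the objects of Section~\ref{sec:rec}
around the $i$th source. Thus $\sigma_n^i=u(s_i,R)$, and the sets $\KK_n^i$ are
independent.

\smallskip
\noindent\textbf{Step 1: $W(\mathbf s)\asymp1$.}
Let $I\subset\{1,\dots,k\}$ be nonempty, and let $K_i\subset x_i^N+\B^{n-1}$ for
$i\in I$. We claim that
\begin{equation}\label{eq:multi}
 \mu\bigl(\ell\text{ meets $K_i$ and leaves }x_i^N+\B^n\text{ for all }i\in I\bigr)
 \asymp\prod_{i\in I}\frac{\Capa(K_i)}R .
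\end{equation}
To see this, apply~\eqref{eq:cut} at one index $i_0\in I$. The complement must visit the
other sets in some order. Each of them costs a factor of order $\Capa(K_i)/R$, and the
last stretch costs order $1/R$. For the lower bound, keep only the complements that
avoid $x_{i_0}^N+\B^{n-1}$, so that no loop is counted twice. The orders are unchanged,
because the Green function killed on this ball is at least $c/R$ between the points
involved.

On $E(\mathbf s)$, each $\KK_n^i$ is hit by a loop that leaves $x_i^N+\B^n$. Put
$Y_i=\Capa(\KK_n^i)/R$ if $\KK_n^i\subset x_i^N+\B^{n-1}$, and $Y_i=1$ otherwise. Group
the indices of the first kind according to the loop that hits them. Palm's formula
and~\eqref{eq:multi} give
\begin{equation}\label{eq:Y}
 \Pp(E(\mathbf s)\mid\KK_n^1,\dots,\KK_n^k)\le C\prod_iY_i .
\end{equation}
By~\eqref{eq:out}, $\Ee Y_i\le A^i_{n-1}/R+\sigma^i_{n-1}\le C\sigma_n^i$, and so
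$W\le C$. Conversely, a single loop meeting all the sets $\KK^i_{n-1}$ realizes
$E(\mathbf s)$. By~\eqref{eq:multi} and~\eqref{eq:out},
$\Pp(E(\mathbf s))\ge c\prod_i(A^i_{n-1}/R)\ge c\prod_i\sigma_n^i$.

\smallskip
\noindent\textbf{Step 2: changing the sources.}
We claim that $W(\mathbf s)-W(\mathbf s')\to0$ as $w\to\infty$, uniformly in $N$ and in
$\mathbf s,\mathbf s'\in[1,r_{n-w}]^k$. It suffices to change one coordinate, say the
first.

Fix $m\ge1$. Proposition~\ref{prop:forget}, applied at radius $r_{n-m}$ to the sources
$\B_{s_i}$ and $\{0\}$, shows together with~\eqref{eq:const} that
$\sigma^i_{n-m}/\sigma^i_n\to\Lambda^{m\xi}$ uniformly as $w\to\infty$. For large $w$,
\eqref{eq:out} then gives
\[
 \Ee\bigl[Y_i;\ \KK_n^i\subset x_i^N+\B^{n-m}\bigr]\le A^i_{n-m}/R
 \le C\Lambda^{-m}\sigma^i_{n-m}\le C\Lambda^{-m(1-\xi)}\sigma_n^i .
\]
Let $\mathsf G$ be the event that $\KK_n^i\not\subset x_i^N+\B^{n-m}$ for every $i\ge2$.
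By~\eqref{eq:Y}, its complement contributes at most $C\Lambda^{-m(1-\xi)}$ to
$W(\mathbf s)$ and to $W(\mathbf s')$. Moreover,
$\Pp(\mathsf G)\le C\Lambda^{km}\prod_{i\ge2}\sigma_n^i$.

Now condition on the loops that avoid $x_1^N+\B^n$. They determine $\mathsf G$. Given
these loops, $E(\mathbf s)$ and $E(\mathbf s')$ are the same function of the partitions
$\OO$ associated with the two choices of the first source.
Proposition~\ref{prop:forget} yields
\[
 |W(\mathbf s)-W(\mathbf s')|\le C\Lambda^{km}w^{-2}+C\Lambda^{-m(1-\xi)} .
\]
Since $\xi<1$, the claim follows by letting $w\to\infty$ and then $m\to\infty$.

\smallskip
\noindent\textbf{Step 3: passage to the limit.}
Write $\boldsymbol\eps=(\eps_1,\dots,\eps_k)$ and
$a_N:=c_*^{-k}N^{k\xi}\Pp(E(1,\dots,1))$. By Step~1 and~\eqref{eq:const}, $a_N\asymp1$.
By~\eqref{eq:sandwich} and~\eqref{eq:const}, the ratio of $u(\eps_iN,R)$ to
$c_2(\eps_iN/R)^\xi$ tends to one as $N\to\infty$ and then $\eps_i\to0$. Steps~1 and~2
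thus give
\begin{equation}\label{eq:double}
 \lim_{\boldsymbol\eps\to0}\ \limsup_{N\to\infty}
 \bigl|a_N-(\eps_1\cdots\eps_k)^{-\xi}\,\Pp(E(N\boldsymbol\eps))\bigr|=0 .
\end{equation}
Let $\Phi(\boldsymbol\eps)$ be the Brownian probability in the definition of
$\Gamma_\PP$. A cluster that joins two of the balls is macroscopic. Hence, for fixed
$\boldsymbol\eps$ and small $\eta>0$, Theorem~\ref{thm:limit} gives
\[
 \Phi((1-\eta)\boldsymbol\eps)-o(1)\le\Pp(E(N\boldsymbol\eps))
 \le\Phi((1+\eta)\boldsymbol\eps)+o(1).
\]
Inserting this into~\eqref{eq:double} and letting $\eta\downarrow0$, we find
\[
 \limsup_{N\to\infty}a_N
 \le\liminf_{\boldsymbol\eps\to0}\frac{\Phi(\boldsymbol\eps)}{(\eps_1\cdots\eps_k)^\xi}
 \le\limsup_{\boldsymbol\eps\to0}\frac{\Phi(\boldsymbol\eps)}{(\eps_1\cdots\eps_k)^\xi}
 \le\liminf_{N\to\infty}a_N .
\]
So both limits in the theorem exist in $(0,\infty)$ and are related as stated.

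Finally, the Brownian loop soup is M\"obius invariant~\cite{JL26}. For every $\eta>0$ and
small $\eps$, the set $f(B(x_i,\eps))$ lies between the two balls
$B(f(x_i),(1\pm\eta)|f'(x_i)|\eps)$. The event $\mathcal E_\PP$ is increasing in its
sets, and the limit defining $\Gamma_\PP$ allows arbitrary radii. This
gives~\eqref{eq:cov}. \qed

\end{document}
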